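\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\tp}{\tilde\partial}
\newcommand{\tD}{\tilde D}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\Hs}{\mathcal H}
\newcommand{\bu}{\mathbf u}
\newcommand{\bU}{\mathbf U}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Zero-thickness limit of supersonic shear layers]{The Zero-Thickness Limit of Supersonic Shear Layers for the Compressible Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that supersonic vortex sheets of the two-dimensional compressible Euler equations are limits of smooth solutions. Let $m>1$ be the Mach number, and consider a vortex sheet on $[0,T]$ which is close to the planar one in a Sobolev norm of finite order, as in the existence theory of Coulombel and Secchi. For every small $\varepsilon$ we construct a smooth solution on all of $[0,T]$ which has a shear layer of thickness $\varepsilon$ and converges to the sheet as $\varepsilon\to0$. The sheet need not be analytic. The initial profile of the layer is arbitrary, and may be the $\tanh$ profile, whose unstable modes grow at a rate of order $1/\varepsilon$. The instability is cancelled by a small correction of the data, which contains sound waves travelling towards the layer. It follows that every smooth vortex sheet whose velocity jump exceeds twice the sound speed is locally a limit of smooth flows.
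\end{abstract}

\maketitle

\section{Introduction}

We study the relation between vortex sheets and thin smooth shear layers for the isentropic Euler equations
\begin{equation}\label{euler}
\left\{
\begin{aligned}
&\pa_t\rho+\nabla\cdot(\rho\bu)=0,\\
&\rho(\pa_t\bu+\bu\cdot\nabla\bu)+\nabla P(\rho)=0.
\end{aligned}\right.
\end{equation}
The velocity is $\bu=(u,v)$, and $(x,y)$ ranges over $\T_L\times\R$, with $\T_L=\R/L\mathbb Z$, or over $\R^2$. The pressure law is real analytic near $\rho=1$, and $P'(1)=m^{-2}$.

A \emph{vortex sheet} $(\rho,\bu)$ on $[0,T]$ consists of a front $y=\psi(t,x)$ and of classical solutions $(\rho^\pm,\bu^\pm)$ of \eqref{euler} in $\mathcal D^\pm=\{0<t<T,\ \pm(y-\psi)>0\}$ such that
\begin{equation}\label{RH}
\rho^+=\rho^-,\qquad \pa_t\psi+u^\pm\pa_x\psi=v^\pm\qquad\text{on } y=\psi(t,x).
\end{equation}
The planar sheet is given by $\psi=0$ and $(\rho^\pm,\bu^\pm)=(1,\pm1,0)$, and $m$ is its Mach number. It is the limit of the steady shear layers $(1,U_s(y/\e),0)$, where $U_s(\pm\infty)=\pm1$. A vortex sheet is meant to describe such a thin layer. Our aim is to decide whether curved, time-dependent sheets are also limits of smooth solutions, on a time interval independent of the thickness.
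\medskip

For incompressible fluids this is known for analytic sheets. Benedetto and Pulvirenti \cite{BP} treated layers of constant vorticity, and Caflisch, Lombardo and Sammartino \cite{CLS} treated smooth layers. Enciso, Fern\'andez and Meyer \cite{EFM1,EFM2} desingularized analytic sheets in two and three dimensions. Analyticity is natural in that setting, because the Kelvin--Helmholtz instability forces sufficiently regular sheets to be analytic, see Lebeau \cite{Le}.
\medskip

Compressible sheets behave differently. Miles \cite{Mi} found that the planar sheet has no growing mode when $m>\sqrt2$. In this range Coulombel and Secchi proved linear estimates \cite{CS1} and then constructed, on any given time interval, vortex sheets of finite Sobolev regularity near the planar one \cite{CS2}. Thus there are many non-analytic supersonic sheets.

Smooth layers do not inherit this stability. Blumen, Drazin and Billings \cite{BDB} and Drazin and Davey \cite{DD} found, by asymptotic and numerical methods, that the $\tanh$ layer is unstable at all Mach numbers. This was recently proved by C.~Wang, Y.~Wang, W.~Wu and Z.~Zhang \cite{WWWZ}, who also observed that for $m>\sqrt2$ the growth rate at a fixed wavenumber vanishes with the thickness. At wavenumbers of order $1/\e$, however, their modes grow like $e^{ct/\e}$. In the linearized dynamics, an error of size $\e^N$ can therefore reach order one in a time of order $\e|\log\e|$, whatever $N$ is. We know of no previous result showing that the sheets of \cite{CS2} are limits of smooth flows, except under symmetry assumptions that exclude the instability; see \cite{Lu} for a viscous limit with circular symmetry.
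\medskip

We show that they are such limits, for any profile of the layer. We only require that $U_s\in C^3(\R)$ and that, for some $\vartheta>0$,
\begin{equation}\label{profile}
\sup_{\pm Y\ge0}e^{\vartheta|Y|}\big|\pa_Y^j(U_s(Y)\mp1)\big|<\infty,\qquad 0\le j\le3.
\end{equation}
Neither monotonicity nor spectral stability is assumed.

\begin{theorem}\label{thm1}
Let $m>1$, $T>0$, $L>0$ and $0<a<1$, and let $U_s$ satisfy \eqref{profile}. There exist $n\in\mathbb N$ and $\kappa,C>0$ with the following property. Let $(\rho,\bu)$ be a vortex sheet on $[0,T]\times\T_L\times\R$ such that
\begin{equation}\label{small}
\|\psi\|_{H^n_{t,x}}+\sum_\pm\|(\rho^\pm-1,u^\pm\mp1,v^\pm)\|_{H^n(\mathcal D^\pm)}\le\kappa .
\end{equation}
Then, for all sufficiently small $\e>0$, system \eqref{euler} has a $C^\infty$ solution $(\rho^\e,\bu^\e)$ on $[0,T]\times\T_L\times\R$ with the following properties.
\begin{enumerate}
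\item We have $\frac12\le\rho^\e\le2$ and $|\bu^\e|+\e|\nabla(\rho^\e,\bu^\e)|\le C$.
\item We have
\[
|(\rho^\e,\bu^\e)-(\rho,\bu)|\le C\e^a\qquad\text{if } |y-\psi(t,x)|\ge C\e^a,
\]
and $\sup_{0\le t\le T}\|(\rho^\e,\bu^\e)(t)-(\rho,\bu)(t)\|_{L^2}\le C\e^{a/2}$.
\item There is a smooth function $\psi_0^\e(x)=\psi(0,x)+O(\e^a)$ such that, at $t=0$,
\[
\bu^\e=\frac{\bu^++\bu^-}{2}+U_s\Big(\frac{y-\psi^\e_0(x)}{\e}\Big)\frac{\bu^+-\bu^-}{2}+O(\e^a)
\]
uniformly in $(x,y)$. Here $\bu^\pm$ is continued across the front as a function independent of $y$.
\end{enumerate}
For sheets on $\R^2$ and any given $R>0$, the same conclusions hold on $[0,T]\times\{x^2+y^2\le R^2\}$, with constants depending on $R$ instead of $L$.
\end{theorem}

No smallness is needed for the local statement.

\begin{theorem}\label{thm2}
Consider a piecewise $C^\infty$ vortex sheet near a space-time point of its front. Assume that, at this point, $P$ is analytic, $P'(\rho)>0$ and
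\[
|\bu^+-\bu^-|>2\sqrt{P'(\rho)}.
\]
Then, in a fixed neighborhood of this point, the sheet is the limit of a bounded family of $C^\infty$ solutions of \eqref{euler}. The convergence is locally uniform away from the front.
\end{theorem}

\begin{remark}
For $m>\sqrt2$, Theorem \ref{thm1} applies to the solutions of \cite{CS2} that are small in $H^n$. It also applies for $1<m\le\sqrt2$ to those sheets that exist, although the planar sheet is violently unstable when $m<\sqrt2$. The proof does not use the well-posedness of the limit problem.
\end{remark}

\begin{remark}
The initial data are constructed together with the solution, and only their leading part is prescribed in (3). We do not claim convergence for all data of this form. By \cite{WWWZ}, no stability estimate uniform in $\e$ can hold in Sobolev spaces for the linearization at the $\tanh$ layer. The theorem shows that the instability does not prevent the limit.
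\end{remark}

\begin{remark}
By the classical energy method, each smooth flow $(\rho^\e,\bu^\e)$ on $\T_L\times\R$ is the inviscid limit of the compressible Navier--Stokes solutions with the same data. If $\e$ tends to zero slowly with the viscosity, the sheet becomes a strong vanishing viscosity limit of smooth solutions with converging data. This argument does not cover layers whose thickness is the square root of the viscosity.
\end{remark}

{\bf Notations:}
\begin{itemize}
\item Constants $C$ do not depend on $\e$, on the frequency, or on the sheet satisfying \eqref{small}. From Section 3 to Section 6.1, $\nabla=(\pa_t,\pa_x)$.
\item $\ell=\e|\log\e|^2$, $\ \theta=9/10$, $\ c_*=\sup|U_s|+3$, and $d=2c_*T+R+6$, with $R=0$ in the periodic case.
\item In the periodic case $\Omega=[0,T]\times\T_L$. In the case of $\R^2$ we set $\Omega=[0,T]\times[-d,d]$ and $L=2d+4$. In both cases $\Omega$ is a subset of the torus $\T^2=\T_{T+4}\times\T_L$.
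\item $\Gamma$ is the dual lattice of $\T^2$, and $e_\xi=e^{i\xi\cdot(t,x)}$ for $\xi\in\Gamma$. The operator $S_r$ is the Fourier truncation to $|\xi|\le r$.
\end{itemize}

\section{Sketch of the proof}

For a flow with gradient of order $1/\e$, the energy method amplifies errors by at most $e^{C/\e}$. It is therefore enough to build an approximate solution with error $e^{-\e^{-3/2}}$. A formal expansion gives only a power of $\e$. We remove the rest of the error without solving the unstable initial value problem.

\subsection{The linearized system}
We label material curves by a variable $z$, so that the layer stays in $|z|\le\ell$. The linearized equations then become an ordinary differential equation in $z$. On the two sides of the planar layer, a pressure disturbance with frequency $(\tau,\eta)$ in $(t,x)$ satisfies
\[
\pa_z^2\dot H=\big(\eta^2-m^2(\tau\pm\eta)^2\big)\dot H .
\]
Since $|\tau+\eta|+|\tau-\eta|\ge2|\eta|$ and $m>1$, \emph{for every nonzero frequency at least one of these two equations is oscillatory}. On the other side we solve a boundary value problem, using the energy in time. We then continue the solution in $z$, first through the layer and then through the oscillatory side, where $z$ can serve as the evolution variable. The solution contains incoming sound waves. Because we allow them, no dispersion relation has to be inverted, and the unstable eigenvalues play no role.

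\subsection{The nonlinear system}
We measure the error with the Fourier weight $e^{\varphi(|\xi|)}$, where
\[
\varphi(r)=s\log(1+r)+(r/\Lambda)^{\theta}
\]
and $\Lambda$ is a small negative power of $\e$. Below $\Lambda$ this is a Sobolev weight, so it accommodates a non-analytic sheet. Above $\Lambda$ it is a Gevrey weight. For $k\le\e^{-2}$, the linear problem at frequency $k$ is solved with a loss $e^{\mu\varphi(k)}$, where $\mu$ is small. A crude bound suffices inside the layer, because the layer is thin. The concavity of $\varphi$ gives a gain in the nonlinear errors which exceeds this loss. We correct the frequencies one at a time up to $\e^{-2}$, and the remaining error is $e^{-\varphi(\e^{-2})}\ll e^{-\e^{-3/2}}$.

Several ingredients are classical. Coordinates that follow material curves are used in \cite{Za,CS2,EFM1}. The good unknown in Lemma \ref{lem:sym} is Alinhac's \cite{Al}. The exchange of time and space variables comes from boundary control in one dimension \cite{Ci}. The organization of a Nash--Moser scheme as a fixed point problem for the source follows H\"ormander \cite{Ho}.

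Section 3 contains the coordinates and the first approximation. The linear result is stated in Section 4 and proved in Section 5. Section 6 treats the nonlinear system and completes the proofs of the theorems.

\section{The Euler equations in layer coordinates}

\subsection{The coordinates}
Let $H=\int_1^\rho P'(r)r^{-1}dr$ be the enthalpy, and put $\beta(H)=1/P'(\rho)$, so that $\beta(0)=m^2$. For $\bU=(H,u,v)$, system \eqref{euler} takes the symmetric form
\begin{equation}\label{sym}
\beta(H)(\pa_t+u\pa_x+v\pa_y)H+u_x+v_y=0,\qquad (\pa_t+u\pa_x+v\pa_y)\bu+(H_x,H_y)=0 .
\end{equation}
Set $y=\Phi(t,x,z)$ with $|z|\le d$. For $V=(H,\Phi,u,v,J)$, regarded as a function of $(t,x,z)$, put $D=\pa_t+u\pa_x$ and
\begin{equation}\label{N}
\N(V)=\begin{pmatrix}
H_z+JDv\\ \Phi_z-J\\ Du+H_x+\Phi_xDv\\ DJ+J\big(u_x+\beta(H)DH\big)\\ D\Phi-v
\end{pmatrix}.
\end{equation}
In these variables $\pa_y$ becomes $\Phi_z^{-1}\pa_z$, $\pa_x$ becomes $\pa_x-\Phi_x\Phi_z^{-1}\pa_z$, and the material derivative becomes $D-\N_5\Phi_z^{-1}\pa_z$. Moreover,
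\begin{equation}\label{div}
v_z-\Phi_xu_z=DJ+D\N_2-\pa_z\N_5 .
\end{equation}
Hence, if $\Phi_z>0$ and $\N_2=\N_5=0$, then \eqref{sym} is equivalent to $\N(V)=0$.

Fix a smooth function $\chi_1$ with values in $[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Define
\[
U_\e(z)=U_s(z/\e)+\sum_\pm\chi_1(\pm z/\ell)\big(\pm1-U_s(z/\e)\big),\qquad \bar V=(0,z,U_\e(z),0,1).
\]
Then $U_\e=\pm1$ for $\pm z\ge\ell$, $\ |U_\e-U_s(\cdot/\e)|\le C\e$, and $\N(\bar V)=0$.

\subsection{Function spaces}
Let $\varpi(z)=\e$ for $|z|\le\ell$ and $\varpi(z)=1$ for $|z|>\ell$. We denote by $\X$ the space $W^{3,\infty}(-d,d)$ with the norm
\[
|f|_\X=\sum_{j=0}^3\frac1{j!}\|\varpi^j\pa_z^jf\|_{L^\infty}.
\]
It is a Banach algebra, and $|U_\e|_\X\le C$. For a concave nondecreasing weight $\omega$ on $[0,\infty)$ with $\omega(0)=0$, and for $f$ defined on $\T^2\times[-d,d]$, let
\[
\|f\|_{\omega,j}=\sum_{\xi\in\Gamma}(1+|\xi|)^je^{\omega(|\xi|)}|\hat f(\xi)|_\X,\qquad \|f\|_\omega=\|f\|_{\omega,0}.
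\]
These norms are submultiplicative and invariant under complex conjugation. For a number $\lambda\ge0$, the weight $r\mapsto\lambda r$ is also denoted by $\lambda$.

The normal derivatives enter \eqref{N} linearly, with constant coefficients. Therefore
\begin{equation}\label{lin}
\N'(V)W=\operatorname{diag}(1,1,0,0,0)\,\pa_zW+B_0(V)\pa_tW+B_1(V)\pa_xW+B_2(V)W,
\end{equation}
where the entries of $B_i$ are polynomials in $u$, $J$, $\nabla V$, $\beta(H)$ and $\beta'(H)$. Expanding $\beta$ in a power series, we find $\kappa_0,C>0$, independent of $\omega$, such that
\begin{equation}\label{lip}
\|B_i(V)\|_\omega\le C,\qquad\|B_i(V)-B_i(V')\|_\omega\le C\|V-V'\|_{\omega,1}
\end{equation}
whenever $\|V-\bar V\|_{\omega,1}\le\kappa_0$ and $\|V'-\bar V\|_{\omega,1}\le\kappa_0$.

From now on,
\begin{equation}\label{phi}
\varphi(r)=s\log(1+r)+(r/\Lambda)^\theta,\qquad s\ge8,\qquad 1\le\Lambda\le\e^{-1/20}.
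\end{equation}
Let $0<c_0\le2^{-10}$ be a constant to be fixed later. For $k\ge3/c_0$ we write
\[
\mu=\frac{c_0}{40},\qquad\lambda=\frac{\varphi(k)}k,\qquad\varphi_k(r)=\varphi(k+r)-\varphi(k).
\]

\begin{lemma}\label{lem:weight}
We have $\varphi_k(r)\le\min\{\theta\lambda r,\varphi(r)\}$. Moreover, for $|\zeta|=k$,
\begin{align}
\|S_{c_0k}f\|_{\lambda,2}&\le\|f\|_{3\varphi/4},\label{w1}\\
\|(1-S_{c_0k})f\|_{\varphi_k,j}&\le e^{-4\mu\varphi(k)}\|f\|_{\varphi,j},\label{w2}\\
\|e_\zeta f\|_{\varphi,j}&\le(1+k)^je^{\varphi(k)}\|f\|_{\varphi_k,j}.\label{w3}
\end{align}
\end{lemma}

\begin{proof}
The function $\varphi$ is concave, and $r\varphi'(r)\le\theta\varphi(r)$ for $r\ge3$. This gives the first claim, and also
\[
\varphi(c_0k)\ge c_0^\theta\varphi(k)\ge2c_0\varphi(k).
\]
By concavity, $\lambda r\le\varphi(r)/2$ for $r\le c_0k$. Together with $(1+r)^2\le e^{\varphi(r)/4}$, this proves \eqref{w1}. The function $\varphi-\varphi_k$ is increasing, and its value at $c_0k$ is at least $(2-\theta)c_0\varphi(k)\ge4\mu\varphi(k)$. This proves \eqref{w2}. Finally, \eqref{w3} follows from $\varphi(|\zeta+\xi|)\le\varphi(k)+\varphi_k(|\xi|)$.
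\end{proof}

\subsection{The first approximation}
Consider a sheet satisfying \eqref{small}, with $\kappa$ small. In the case of $\R^2$, we use only its $C^{n-2}$ norm on a bounded set that depends on $T$ and $d$. In this subsection $\|f\|_{C^j}=\max_{i\le j}\sup_{(t,x)}|\nabla^if|_\X$, and $n'=n-12$.

The flow of $\bu^\pm$ preserves the front and is close to a uniform translation. It carries the curves $y=\psi(0,x)+z$, with $0\le\pm z\le d$, to graphs $y=\Phi^\pm(t,x,z)$. We obtain solutions $V^\pm$ of $\N(V^\pm)=0$ which are within $C\kappa$ of $(0,z,\pm1,0,1)$ in $C^{n-3}_{t,x,z}$. They satisfy $J^\pm=1$ at $t=0$. By \eqref{RH}, the pairs $(H^\pm,\Phi^\pm)$ have a common trace $(H_*,\psi)$ at $z=0$.

Inside the layer we solve $\N_3=\N_4=\N_5=0$ with $(H,\Phi)=(H_*,\psi)$. This means that $v=\psi_t+u\psi_x$ and
\begin{equation}\label{layer}
\left\{\begin{aligned}
&(1+\psi_x^2)Du+\pa_xH_*+\psi_x(\psi_{tt}+2u\psi_{tx}+u^2\psi_{xx})=0,\\
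&DJ+J\big(u_x+\beta(H_*)DH_*\big)=0 .
\end{aligned}\right.
\end{equation}
For a parameter $|\alpha|\le\sup|U_s|$ we take the initial data
\[
u=\tfrac{1+\alpha}2u^+(0,x,0)+\tfrac{1-\alpha}2u^-(0,x,0),\qquad J=1.
\]
The method of characteristics gives a solution $Q^l(t,x;\alpha)=(u,v,J)$ on $\Omega$, within $C\kappa$ of $(\alpha,0,1)$ in $C^{n-5}_{t,x,\alpha}$. By uniqueness, $Q^l(\cdot\,;\pm1)$ is the trace at $z=0$ of $Q^\pm=(u^\pm,v^\pm,J^\pm)$.

We define the composite state $V^c$ by
\begin{gather}
(u^c,v^c,J^c)=Q^l(t,x;U_\e(z))+\sum_\pm\chi_1(\pm z/\ell)\big(Q^\pm(t,x,z)-Q^\pm(t,x,0)\big),\label{comp1}\\
H^c=H_*-\int_0^zJ^c(\pa_t+u^c\pa_x)v^c\,dz',\qquad\Phi^c=\psi+\int_0^zJ^c\,dz'.\label{comp2}
\end{gather}
Then $\N_1(V^c)=\N_2(V^c)=0$. In $|z|\le\ell$, the state $V^c$ differs from $(H_*,\psi,Q^l(\cdot\,;U_\e))$ by $O(\ell)$, and so do its derivatives in $\nabla$ and $\e\pa_z$. In $\pm z\ge\ell$, the difference $V^c-V^\pm$ is $O(\ell)$ and does not depend on $z$. Hence
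\begin{equation}\label{Vc}
\|V^c-\bar V\|_{C^{n'+2}(\Omega)}\le C\kappa,\qquad\|\N(V^c)\|_{C^{n'}(\Omega)}\le C\ell .
\end{equation}

\begin{proposition}\label{prop:app}
Let $s\ge8$, $a\in(0,1)$ and $\kappa_2>0$. There exist $n$, $\kappa$ and $\varsigma\in(0,\frac1{20}]$ such that the following holds with $\Lambda=\e^{-\varsigma}$ and $\e$ small. There are real functions $V^0,F^0$ on $\T^2\times[-d,d]$ with $\N(V^0)=F^0$ on $\Omega\times[-d,d]$ and
\[
\|V^0-\bar V\|_{\varphi,1}\le\kappa_2,\qquad\|F^0\|_\varphi\le\e^a,\qquad\|V^0-V^c\|_{C^4(\Omega)}\le C\ell .
\]
\end{proposition}

\begin{proof}
Choose $p>1$ with $1-\frac1p>a$. Then choose $\varsigma\le\frac1{20}$ with $\varsigma(s+3)<1-\frac1p-a$. Finally choose $n$ so that $n'\ge ps+5$ and $\varsigma(n'-8)\ge1$.

Extend $(u^c-U_\e,v^c,J^c-1,H_*,\psi)$ from $\Omega$ to $\T^2$ by reflection and cutoff in $(t,x)$, and define $H^c,\Phi^c$ everywhere by \eqref{comp2}. Apply $S_\Lambda$ to $u^c,v^c,J^c,H_*,\psi$, and complete the result by \eqref{comp2} to a state $V^0$. Thus $\N_1$ and $\N_2$ vanish identically at $V^c$ and at $V^0$. Since $(|\xi|/\Lambda)^\theta\le1$ for $|\xi|\le\Lambda$, the algebra property gives
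\[
\|V^0-\bar V\|_{p\varphi,1}\le C\kappa,\qquad\|V^0-V^c\|_{C^4(\T^2)}\le C\Lambda^{8-n'}\le C\ell .
\]
For small $\kappa$ we deduce that $\|\N(V^0)\|_{p\varphi}\le C$. By \eqref{Vc} and Taylor's formula, the tangential derivatives of $\N(V^0)$ of order at most three are $O(\ell)$ in $\X$ on the $\Lambda^{-1}$-neighborhood of $\Omega$.

Let $\chi_\Lambda$ be the convolution of the indicator function of the $(2\Lambda)^{-1}$-neighborhood of $\Omega$ with a mollifier of radius $(2\Lambda)^{-1}$ and Gevrey index $21/20$. Then $|\hat\chi_\Lambda(\xi)|\le C\exp(-c(|\xi|/\Lambda)^{20/21})$. Since $20/21>\theta$, we have $\|\chi_\Lambda\|_{p\varphi}\le C\Lambda^{ps+2}$. The function $F^0=\chi_\Lambda\N(V^0)$ therefore satisfies
\[
\|F^0\|_0\le C\|F^0\|_{C^3}\le C\Lambda^3\ell,\qquad\|F^0\|_{p\varphi}\le C\Lambda^{ps+2}.
\]
H\"older's inequality gives $\|F^0\|_\varphi\le C\Lambda^{s+3}\ell^{1-1/p}\le\e^a$ for small $\e$.
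\end{proof}

\section{The linearized system}

We solve the linearized system for a source with a single tangential frequency. No initial or boundary conditions are imposed. The next proposition is the only place where the assumption $m>1$ is used, and its proof is given in Section 5.

\begin{proposition}\label{prop:high}
There exist $c_0$, $s$, $k_1\ge3/c_0$ and $\kappa_1\le\kappa_0/3$ such that the following holds for small $\e$, uniformly in $\Lambda$ as in \eqref{phi}. Let $\zeta\in\Gamma$ with $k_1\le k=|\zeta|\le\e^{-2}$. Let $V=S_{c_0k}V$ be real, with $\|V-\bar V\|_{\lambda,2}\le\kappa_1$. Then for every $F\in\X^5$ there are functions $W,\mathcal R$ on $\T^2\times[-d,d]$ such that
\begin{gather}
\N'(V)W=Fe_\zeta+\mathcal R\qquad\text{for }0\le t\le T,\label{eqW}\\
k\|e_{-\zeta}W\|_{\varphi_k,1}\le e^{\mu\varphi(k)}|F|_\X,\qquad\|e_{-\zeta}\mathcal R\|_{\varphi_k}\le e^{-\mu\varphi(k)}|F|_\X .\label{estW}
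\end{gather}
The map $(V,F)\mapsto(W,\nabla W,\mathcal R)$ is continuous for uniform convergence.
\end{proposition}

Fix a cutoff $\chi(t)$ of Gevrey index $21/20$, supported in $(-1,T+1)$ and equal to $1$ near $[0,T]$. For $\gamma\ge1$ we regard $E_\pm=\chi(t)e^{\pm\gamma t}$ as functions on $\T^2$. The Leibniz rule and the inequality $\gamma^j\le j!\,e^\gamma$ give $|\hat E_\pm(\xi)|\le e^{C\gamma}\exp(-c|\xi|^{20/21})$. Hence
\begin{equation}\label{E}
\|E_\pm\|_{\varphi,1}\le C_se^{C\gamma},
\end{equation}
where only $C_s$ depends on $s$.

For bounded frequencies it is enough to linearize at the planar layer.

\begin{lemma}\label{lem:low}
For every $s$ and $k_0$ there is $C_*$, independent of $\e$ and $\Lambda$, with the following property. For $|\zeta|<k_0$ and $F\in\X^5$ there are $W,\mathcal R$ which satisfy \eqref{eqW} with $V=\bar V$, and
\[
\|W\|_{\varphi,1}\le C_*|F|_\X,\qquad\|\mathcal R\|_\varphi\le\tfrac14|F|_\X .
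\]
The map $F\mapsto(W,\nabla W,\mathcal R)$ is continuous for uniform convergence.
\end{lemma}

\begin{proof}
Take $\gamma=1$ and $f=(S_rE_-)Fe_\zeta$. We look for $W=E_+w$, where $w=(\dot H,\dot\Phi,\dot u,\dot v,\dot J)$ solves $e^{-t}\N'(\bar V)e^tw=f$. For each of the finitely many frequencies $(\tau,\eta)$ of $f$, put $\sigma=1+i(\tau+U_\e\eta)$. The system reads
\begin{gather*}
\dot H_z+\sigma\dot v=f_1,\qquad\dot\Phi_z-\dot J=f_2,\\
\sigma\dot u+i\eta\dot H=f_3,\qquad\sigma\dot J+i\eta\dot u+m^2\sigma\dot H=f_4,\qquad\sigma\dot\Phi-\dot v=f_5 .
\end{gather*}
Since $|\sigma|\ge1$, the last three equations determine $\dot u,\dot J,\dot v$. What remains is a linear ordinary differential equation for $(\dot H,\dot\Phi)$, with coefficients bounded in $\X$. We solve it with zero data at $z=0$. Then \eqref{eqW} holds with
\[
\mathcal R=-E_+\big((1-S_r)E_-\big)Fe_\zeta .
\]
We fix $r$ so large that $\|\mathcal R\|_\varphi\le\frac14|F|_\X$. This choice is uniform in $\Lambda\ge1$, and it determines $C_*$.
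\end{proof}

\section{The proof of Proposition \ref{prop:high}}

Write $\zeta=(\tau,\eta)$. We assume that
\begin{equation}\label{side}
|\tau+\eta|\ge|\eta| .
\end{equation}
Otherwise $|\tau-\eta|\ge|\eta|$, and the same proof applies with the two sides of the layer exchanged. Set
\[
\gamma=\nu\varphi(k),\qquad q=k/\gamma .
\]
The parameters are chosen in the order $c_0,\nu,s,\kappa_1,k_1$, and then $\e$ is taken small. In this section the constants $C$ are independent of $\nu,s,\kappa_1,k_1$. We take $\nu\le1$, $\nu s$ large and $\kappa_1/\nu$ small. We take $k_1$ so large that $\gamma$ and $q$ are large and $\lambda\le1$. Since $e^\gamma\ge k^{\nu s}$, each factor $Ck^C$ that appears below is at most $e^\gamma$. The same is true of the constant $C_s$ in \eqref{E}.

\subsection{The truncated system}
Let $\Hs$ be the Hilbert space of functions on $\T^2$ with the norm
\[
\|w\|^2=\sum_\xi e^{2\lambda|\xi-\zeta|}|\hat w(\xi)|^2 .
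\]
Let $\pi=(\pi_1,\pi_2)$ be the nearest point projection of $\R^2$ onto the disc $|\xi-\zeta|\le c_0k$. We denote by $\tp_t,\tp_x$ the Fourier multipliers with symbols $i\pi_1(\xi),i\pi_2(\xi)$. They are skew-adjoint on $\Hs$, and their norms are at most $2k$.

For a function $h(t,x)$ put $[h]_j=\sum_\xi|\xi|^je^{\lambda|\xi|}|\hat h(\xi)|$. Multiplication by $h$ has norm at most $[h]_0$ on $\Hs$.

\begin{lemma}\label{lem:comm}
Let $\tp$ be $\tp_t$ or $\tp_x$. Then $\|[\tp,h]\|\le[h]_1$. If $h$ is real, then
\[
\|h\tp+(h\tp)^*\|\le5\varphi(k)[h]_1 .
\]
\end{lemma}

\begin{proof}
The first bound follows from Young's inequality, since $\pi$ is $1$-Lipschitz. In the orthonormal Fourier basis of $\Hs$, the entries of $h-h^*$ are
\[
2\hat h(\xi-\xi')\sinh\big(\lambda|\xi-\zeta|-\lambda|\xi'-\zeta|\big).
\]
Hence $\|h-h^*\|\le2\lambda[h]_1$. To conclude, write $h\tp+(h\tp)^*=[h,\tp]+\tp(h-h^*)$ and use $\lambda k=\varphi(k)\ge1$.
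\end{proof}

In $e^{-\gamma t}\N'(V)e^{\gamma t}$ we replace the derivatives $\pa_t,\pa_x$ acting on the unknown by $\tp_t,\tp_x$. Put
\[
\tD=\gamma+\tp_t+u\tp_x,\qquad g=Dv,\qquad b=u_x+\beta DH .
\]
The resulting system for $w=(\dot H,\dot\Phi,\dot u,\dot v,\dot J)$, with source $f$, is
\begin{align}
&\pa_z\dot H+J\tD\dot v+g\dot J+Jv_x\dot u=f_1,\label{L1}\\
&\pa_z\dot\Phi-\dot J=f_2,\label{L2}\\
&\tD\dot u+\tp_x\dot H+\Phi_x\tD\dot v+g\tp_x\dot\Phi+(u_x+\Phi_xv_x)\dot u=f_3,\label{L3}\\
&(\tD+b)\dot J+J\tp_x\dot u+J\beta\tD\dot H+(J_x+J\beta H_x)\dot u+J\beta'(DH)\dot H=f_4,\label{L4}\\
&\tD\dot\Phi+\Phi_x\dot u-\dot v=f_5 .\label{L5}
\end{align}

Substituting $\dot v$ from \eqref{L5} into \eqref{L3}, we get
\[
\mathsf K\dot u=f_3+\Phi_x\tD f_5-\tp_x\dot H-(\Phi_x\tD^2+g\tp_x)\dot\Phi,\qquad
\mathsf K=\tD+\Phi_x\tD\Phi_x+u_x+\Phi_xv_x .
\]
The bound $[u]_1\le\kappa_1$ holds also inside the layer, because $U_\e$ does not depend on $(t,x)$. By Lemma \ref{lem:comm}, the real parts of $\mathsf K$ and of $\tD+b$ are at least $\gamma-C\kappa_1\varphi(k)\ge\gamma/2$. These bounded operators are therefore invertible, and
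\begin{equation}\label{inv}
\|\mathsf K^{-1}\|\le2/\gamma,\qquad\|(\tD+b)^{-1}\|\le2/\gamma .
\end{equation}
Thus \eqref{L3}--\eqref{L5} express $\dot u,\dot v,\dot J$ in terms of $f$ and $\Xi=(\dot H,k\dot\Phi)$, with
\[
\|\dot u\|+\|\dot v\|\le Cq(\|\Xi\|+\|f\|),\qquad\|\dot J\|\le Cq^2(\|\Xi\|+\|f\|).
\]
The whole system becomes an ordinary differential equation in $\Hs^2$ on $[-d,d]$:
\begin{equation}\label{ode}
\pa_z\Xi=\mathcal A(z)\Xi+\mathcal B(z)f,\qquad\|\mathcal A(z)\|+\|\mathcal B(z)\|\le Ckq^2 .
\end{equation}
No $z$-derivative of $V$ occurs in $\mathcal A$ or $\mathcal B$.

\subsection{The two sides of the layer}
In $|z|\ge\ell$ the $z$-derivatives of the coefficients are bounded. There we introduce $Y=(Y_1,Y_2,Y_3)$ by
\[
Y_1=\dot H+g\dot\Phi,\qquad Y_2=(\tD+b)\dot\Phi,\qquad Y_3=\dot u-J^{-1}u_z\dot\Phi .
\]
By \eqref{inv},
\begin{equation}\label{equiv}
\gamma\|\dot\Phi\|+\|\tD\dot\Phi\|\le C\|Y_2\|,\qquad\|(Y_1,Y_2)\|\le C\|\Xi\|\le Cq\|(Y_1,Y_2)\| .
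\end{equation}
Define the real symmetric matrices
\[
A_0=J\begin{pmatrix}\beta&0&0\\0&1&\Phi_x\\0&\Phi_x&1+\Phi_x^2\end{pmatrix},\quad
A_1=J\begin{pmatrix}0&0&1\\0&0&0\\1&0&0\end{pmatrix},\quad
A_2=\begin{pmatrix}0&1&0\\1&0&0\\0&0&0\end{pmatrix}.
\]
Let $\mathsf M$ be the self-adjoint part of $-i\big(A_0\tp_t+(uA_0+A_1)\tp_x\big)$ on $\Hs^3$.

\begin{lemma}\label{lem:sym}
In $|z|\ge\ell$, every solution of \eqref{L1}--\eqref{L5} satisfies
\begin{equation}\label{symY}
A_2\pa_zY+\gamma A_0Y+i\mathsf MY=G,\qquad\|G\|\le\tfrac\gamma4\|Y\|+Ck\|f\| .
\end{equation}
\end{lemma}

\begin{proof}
We write $\simeq$ for equality up to a term bounded by $C(\|Y\|+k\|f\|)$. Let $h$ be a coefficient with $[h]_0+[h]_1\le C$, such as $g$, $b$, $\Phi_x$ or $J^{-1}u_z$. Lemma \ref{lem:comm} and \eqref{equiv} give
\[
\tD(h\dot\Phi)\simeq0,\qquad\tp_x(h\dot\Phi)\simeq h\tp_x\dot\Phi .
\]
In particular, $\tD\dot H\simeq\tD Y_1$ and $\tD\dot u\simeq\tD Y_3$. We also have $\dot H\simeq0$, $\dot u\simeq0$ and $\dot\Phi\simeq0$. By \eqref{L5},
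\[
\dot v=Y_2+\Phi_xY_3+(\Phi_xJ^{-1}u_z-b)\dot\Phi-f_5,\qquad\text{so that}\quad\tD\dot v\simeq\tD Y_2+\Phi_x\tD Y_3 .
\]
From \eqref{L2} and \eqref{L4} we obtain
\begin{align*}
\pa_zY_2&=(\tD+b)(\dot J+f_2)+u_z\tp_x\dot\Phi+b_z\dot\Phi\\
&\simeq-J\tp_x\dot u+u_z\tp_x\dot\Phi-J\beta\tD\dot H\simeq-J\tp_xY_3-J\beta\tD Y_1 .
\end{align*}
Adding $g$ times \eqref{L2} to \eqref{L1} cancels $\dot J$ and gives
\[
\pa_zY_1+J(\tD Y_2+\Phi_x\tD Y_3)\simeq0 .
\]
Finally, \eqref{L3} gives
\[
\Phi_x\tD Y_2+(1+\Phi_x^2)\tD Y_3+\tp_xY_1\simeq0 .
\]
These three relations say that $A_2\pa_zY+A_0\tD Y+A_1\tp_xY\simeq0$. By Lemma \ref{lem:comm}, the operator $A_0\tp_t+(uA_0+A_1)\tp_x$ differs from $i\mathsf M$ by $O(\kappa_1\varphi(k))$. Since $C(1+\kappa_1\varphi(k))\le\gamma/4$, we get \eqref{symY}.
\end{proof}

Below the layer we use the energy in time.

\begin{lemma}\label{lem:below}
Equation \eqref{ode} has a unique solution on $[-d,-\ell]$ with $\dot\Phi(-d)=0$ and $Y_1(-\ell)=0$. It satisfies $\sup\|\Xi\|\le Ck^5\sup\|f\|$.
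\end{lemma}

\begin{proof}
We have $A_0=\operatorname{diag}(m^2,1,1)+O(\kappa_1)$ in operator norm. Pairing \eqref{symY} with $Y$ and taking real parts, we find
\begin{equation}\label{energy}
\pa_z\re\langle Y_1,Y_2\rangle+\tfrac\gamma2\|Y\|^2\le Ck\|f\|\|Y\| .
\end{equation}
The boundary conditions give $Y_2(-d)=Y_1(-\ell)=0$. Hence $\|Y\|_{L^2_z}\le Cq\|f\|_{L^2_z}$. By \eqref{equiv} and \eqref{ode}, we get $\|\Xi\|_{H^1_z}\le Ckq^4\|f\|_{L^2_z}$. This proves the estimate and the uniqueness.

For existence, let $\Theta(z)p=Y_1(z)$, where $\Xi$ solves \eqref{ode} with $f=0$ and $\Xi(-d)=(p,0)$. The family $\Theta(z)$ of operators on $\Hs$ is norm continuous, and $\Theta(-d)=I$. By Gronwall's inequality and \eqref{equiv}, $\|Y(z)\|$ is comparable to $\|p\|$, with constants depending on $k$. Integrating \eqref{energy} over $[-d,z]$ gives
\[
(z+d)\|p\|\le C_k\|\Theta(z)p\| .
\]
Since $\Theta(z)$ is close to $I$ near $z=-d$, it is bounded below uniformly on $[-d,-\ell]$. By the method of continuity, $\Theta(-\ell)$ is invertible. We can therefore add a homogeneous solution to the solution of \eqref{ode} with $\Xi(-d)=0$, so as to obtain $Y_1(-\ell)=0$.
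\end{proof}

Above the layer we use $z$ as the evolution variable.

\begin{lemma}\label{lem:above}
If $c_0$ is small, depending only on $m$, then every solution of \eqref{ode} satisfies
\[
\sup_{[\ell,d]}\|\Xi\|\le e^{C\gamma}\big(\|\Xi(\ell)\|+\sup\|f\|\big).
\]
\end{lemma}

\begin{proof}
For $z\ge\ell$ we have $u=1+O(\kappa_1)$. Thus $\mathsf M$ differs by $O(\kappa_1k)$ from the multiplier with symbol
\[
\begin{pmatrix}m^2(\pi_1+\pi_2)&0&\pi_2\\0&\pi_1+\pi_2&0\\\pi_2&0&\pi_1+\pi_2\end{pmatrix}.
\]
Let $\iota$ be the sign of $\tau+\eta$. By \eqref{side}, $|\tau+\eta|\ge k/3$. At $\pi=\zeta$, the quadratic form of $\iota$ times this matrix is at least
\[
|\tau+\eta|\big(m^2|y_1|^2+|y_2|^2+|y_3|^2-2|y_1||y_3|\big)\ge\tfrac13\big(1-\tfrac1m\big)k|y|^2 .
\]
Since $|\pi-\zeta|\le c_0k$ and $m>1$, it follows that $\iota\mathsf M\ge c_1k$ for some $c_1=c_1(m)>0$, provided $c_0$ and $\kappa_1$ are small. Also $\|\mathsf M\|+\|\pa_z\mathsf M\|\le Ck$.

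Split $Y=(Z,Y_3)$, and write $\mathsf M$ in the corresponding blocks $\mathsf M_{ij}$. The third row of \eqref{symY} contains no $z$-derivative. It gives
\[
\|Y_3+\mathsf M_{22}^{-1}\mathsf M_{21}Z\|\le C(q^{-1}\|Y\|+\|f\|).
\]
As $q$ is large, $\|Y\|\le C(\|Z\|+\|f\|)$. The Schur complement $\mathsf S=\mathsf M_{11}-\mathsf M_{12}\mathsf M_{22}^{-1}\mathsf M_{21}$ is self-adjoint, with $\iota\mathsf S\ge c_1k$ and $\|\mathsf S\|+\|\pa_z\mathsf S\|\le Ck$. The first two rows of \eqref{symY} become
\[
\pa_zZ=-i\begin{pmatrix}0&1\\1&0\end{pmatrix}\mathsf SZ+O(\gamma\|Z\|+k\|f\|).
\]
The inner product of the first term on the right with $\mathsf SZ$ is purely imaginary. Therefore
\[
\big|\pa_z\langle\mathsf SZ,Z\rangle\big|\le Ck\gamma\|Z\|^2+Ck^2\|f\|\|Z\| .
\]
Since $\iota\langle\mathsf SZ,Z\rangle$ is comparable to $k\|Z\|^2$, Gronwall's inequality and \eqref{equiv} give the result.
\end{proof}

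\subsection{End of the proof}
Take $f=(S_{c_0k}E_-)Fe_\zeta$. By \eqref{w1} and \eqref{E},
\[
\|e_{-\zeta}f\|_\lambda\le e^{C\gamma}|F|_\X .
\]
Let $\Xi$ be the solution given by Lemma \ref{lem:below}, continued by \eqref{ode} to all of $[-d,d]$. Across the layer we use only the bound in \eqref{ode}. Since $k\le\e^{-2}$ and $\Lambda\le\e^{-1/20}$, we have
\[
q\le\nu^{-1}\Lambda^\theta k^{1-\theta}\le\nu^{-1}\e^{-1/4},\qquad
\ell kq^2=\ell q^3\gamma\le\nu^{-3}\e^{1/4}|\log\e|^2\,\gamma\le\gamma
\]
for small $\e$. So the layer costs at most a factor $e^{C\gamma}$. Together with Lemma \ref{lem:above}, this gives $\sup_{[-d,d]}\|\Xi\|\le e^{C\gamma}|F|_\X$.

By \eqref{inv}, the derivatives $\varpi^j\pa_z^j$, $j\le3$, of $\mathcal A$, of $\mathcal B$ and of the map $(\Xi,f)\mapsto w$ have norms at most $Ck^C$. Differentiating \eqref{ode}, we obtain $w\in W^{3,\infty}(-d,d;\Hs^5)$ and $\|\varpi^j\pa_z^jw\|\le e^{C\gamma}|F|_\X$ for $j\le3$. In particular,
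\[
|\hat w(\zeta+\xi)|_\X\le e^{C\gamma}e^{-\lambda|\xi|}|F|_\X .
\]
Recall that $\varphi_k(r)\le\frac9{10}\lambda r$ and $1/k\le\lambda\le1$. At the frequency $\zeta+\xi$, the symbols of $\pa_t-\tp_t$ and $\pa_x-\tp_x$ are bounded by $|\xi|$, and they vanish for $|\xi|\le c_0k$. Since $\sum_\xi(1+|\xi|)e^{-\lambda|\xi|/20}\le Ck^3$ and $\lambda c_0k/20=2\mu\varphi(k)$, we conclude that
\begin{equation}\label{west}
\|e_{-\zeta}w\|_{\varphi_k,1}\le e^{C\gamma}|F|_\X,\qquad
\|e_{-\zeta}(\pa-\tp)w\|_{\varphi_k}\le e^{C\gamma-2\mu\varphi(k)}|F|_\X .
\end{equation}

Set $W=E_+w$. On $[0,T]$ we have $E_\pm=e^{\pm\gamma t}$. By \eqref{lin}, equation \eqref{eqW} holds with
\[
\mathcal R=E_+\Big(B_0(V)(\pa_t-\tp_t)w+B_1(V)(\pa_x-\tp_x)w-\big((1-S_{c_0k})E_-\big)Fe_\zeta\Big).
\]
From \eqref{west}, \eqref{lip}, \eqref{w2} and \eqref{E} we get
\[
k\|e_{-\zeta}W\|_{\varphi_k,1}\le e^{C\nu\varphi(k)}|F|_\X,\qquad
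\|e_{-\zeta}\mathcal R\|_{\varphi_k}\le e^{(C\nu-2\mu)\varphi(k)}|F|_\X .
\]
The constant $C$ does not depend on $\nu$, so the choice $\nu=\mu/C$ gives \eqref{estW}.

Finally, $V$ has finitely many Fourier modes, and $\mathcal A$, $\mathcal B$, $\Theta$ involve no $z$-derivative of $V$. These operators, and $\Theta(-\ell)^{-1}$, therefore depend continuously on $V$ for uniform convergence. Hence $w$ depends continuously on $(V,F)$ in $C([-d,d];\Hs^5)$, which proves the last assertion. \qed

\section{The nonlinear system}

We fix $c_0,s,k_1,\kappa_1$ as in Proposition \ref{prop:high}.

\subsection{An exponentially accurate solution}

\begin{proposition}\label{prop:nl}
There exist $\kappa_2,\delta_0,C>0$ such that the following holds for small $\e$, uniformly in $\Lambda$ as in \eqref{phi}. Let $V^0,F^0$ be real, with $\|V^0-\bar V\|_{\varphi,1}\le\kappa_2$ and $\|F^0\|_\varphi\le\delta\le\delta_0$. Then there are real functions $W,\mathcal E$ such that
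\begin{gather*}
\N(V^0+W)=\N(V^0)-F^0+\mathcal E\qquad\text{for }0\le t\le T,\\
\|W\|_{3\varphi/4}\le C\delta,\qquad\|\mathcal E\|_{\varphi/2}\le e^{-\e^{-3/2}} .
\end{gather*}
\end{proposition}

\begin{proof}
Let $k_0\ge k_1$ be a large constant to be fixed below, and let $C_*$ be given by Lemma \ref{lem:low}. We take $\kappa_2$ and $\delta_0$ so small that
\begin{equation}\label{kap}
\kappa_2+2(C_*+2)\delta_0\le\kappa_1 .
\end{equation}
Put $K=\e^{-2}$. List the points $\zeta_1,\dots,\zeta_I$ of $\Gamma\cap\{|\zeta|\le K\}$ in order of increasing modulus. Let $\mathbb B$ be the set of real functions $F=\sum_jF_je_{\zeta_j}$ with $\|F\|_\varphi\le2\delta$. For $F\in\mathbb B$ put $\delta_j=e^{\varphi(|\zeta_j|)}|F_j|_\X$, so that $\sum\delta_j\le2\delta$.

Starting from $V_1=V^0$, we define
\[
V_{j+1}=V_j+\re W_j .
\]
Here $(W_j,\mathcal R_j)$ solves \eqref{eqW} with source $F_je_{\zeta_j}$ and with a background state $\tilde V_j$. If $|\zeta_j|<k_0$, we take $\tilde V_j=\bar V$ and use Lemma \ref{lem:low}. Otherwise we take $\tilde V_j=S_{c_0|\zeta_j|}V_j$ and use Proposition \ref{prop:high}. On $[0,T]$ we then have
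\begin{equation}\label{tele}
\N(V_{j+1})-\N(V_j)=\re\big(F_je_{\zeta_j}+\mathcal R_j+\mathcal Q_j\big),
\end{equation}
where
\[
\mathcal Q_j=\int_0^1\big(\N'(V_j+r\re W_j)-\N'(\tilde V_j)\big)W_j\,dr .
\]
By \eqref{lin}, $\mathcal Q_j$ contains no $z$-derivative. We claim that the construction is well defined and that
\begin{equation}\label{claim}
\|\mathcal R_j\|_\varphi\le\delta_j/4,\qquad\|\mathcal Q_j\|_\varphi\le\delta_j/4 .
\end{equation}

\smallskip
\underline{The case $|\zeta_j|\ge k_0$.} Write $k=|\zeta_j|$. At each step of this kind, \eqref{estW}, \eqref{w3} and H\"older's inequality give
\[
\|W_j\|_0\le e^{(\mu-1)\varphi(k)}\delta_j,\qquad\|W_j\|_{\varphi,1}\le2e^{\mu\varphi(k)}\delta_j,\qquad\|W_j\|_{3\varphi/4}\le2\delta_j .
\]
At the steps with $|\zeta_i|<k_0$ we have $\|W_i\|_{\varphi,1}\le C_*\delta_i$. By induction and \eqref{kap},
\begin{equation}\label{ind}
\|V_j-\bar V\|_{3\varphi/4}\le\kappa_1,\qquad\|V_j-\bar V\|_{\varphi,1}\le\kappa_1e^{\mu\varphi(k)} .
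\end{equation}
The first bound and \eqref{w1} show that $\tilde V_j$ satisfies the hypothesis of Proposition \ref{prop:high}. The second bound and \eqref{w2} give
\[
\|V_j-\tilde V_j\|_{\varphi_k,1}\le\kappa_1e^{-3\mu\varphi(k)} .
\]
Since $\varphi_k(k)\le\theta\varphi(k)$ and $4\mu\le1-\theta$, we also have
\[
\|W_j\|_{\varphi_k,1}\le(1+k)e^{\theta\varphi(k)}\|e_{-\zeta_j}W_j\|_{\varphi_k,1}\le2\delta_je^{-3\mu\varphi(k)}\le\kappa_1e^{-3\mu\varphi(k)} .
\]
Thus \eqref{lip} applies with the weight $\varphi_k$. Using \eqref{w3} and \eqref{estW}, we obtain
\[
\|\mathcal Q_j\|_\varphi\le Ce^{\varphi(k)}e^{-3\mu\varphi(k)}\,k\|e_{-\zeta_j}W_j\|_{\varphi_k,1}\le Ce^{-2\mu\varphi(k)}\delta_j,
\qquad\|\mathcal R_j\|_\varphi\le e^{-\mu\varphi(k)}\delta_j .
\]
This constant $C$ does not depend on $k_0$. We fix $k_0$ so large that \eqref{claim} follows.

\smallskip
\underline{The case $|\zeta_j|<k_0$.} These steps come first, so
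\[
\|V_j+r\re W_j-\bar V\|_{\varphi,1}\le\kappa_2+2C_*\delta .
\]
By \eqref{lip} and Lemma \ref{lem:low}, we have $\|\mathcal Q_j\|_\varphi\le C(\kappa_2+2C_*\delta)C_*\delta_j$ and $\|\mathcal R_j\|_\varphi\le\delta_j/4$. We decrease $\kappa_2$ and $\delta_0$ to get \eqref{claim}.

\smallskip
Set $\mathcal G(F)=\re\sum_j(\mathcal R_j+\mathcal Q_j)$. Then $\|\mathcal G(F)\|_\varphi\le\delta$. Summing \eqref{tele} gives
\[
\N(V_{I+1})=\N(V^0)+F+\mathcal G(F)\qquad\text{for }0\le t\le T .
\]
The map $F\mapsto-S_K(F^0+\mathcal G(F))$ sends $\mathbb B$ into itself. The set $\mathbb B$ is convex. It is compact for uniform convergence, by the Arzel\`a--Ascoli theorem and the lower semicontinuity of the norm of $\X$. The map is continuous in this topology, because there are finitely many steps, each of them is continuous, and $\mathcal Q_j$ involves only $V_j$, $\tilde V_j$, $W_j$ and their first tangential derivatives. Schauder's theorem provides a fixed point $F$.

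For this $F$ we put $W=V_{I+1}-V^0$ and $\mathcal E=(1-S_K)(F^0+\mathcal G(F))$. The equation and the bound on $W$ follow from the above. Since $\varphi(K)\ge(K/\Lambda)^\theta\ge\e^{-7/4}$, we have $\|\mathcal E\|_{\varphi/2}\le2\delta e^{-\varphi(K)/2}\le e^{-\e^{-3/2}}$.
\end{proof}

\subsection{The exact solution}\mbox{}

\smallskip
\underline{\it Proof of Theorem \ref{thm1}.}
Apply Proposition \ref{prop:app} with the above $s$ and $\kappa_2$, and then Proposition \ref{prop:nl} with $\delta=\e^a$. The state $V=V^0+W$ satisfies
\begin{equation}\label{final}
\N(V)=\mathcal E\quad\text{on }\Omega\times[-d,d],\qquad\|V-V^c\|_{C^4(\Omega)}\le C\e^a .
\end{equation}
Put $h=e^{-\e^{-3/2}}$. We have $\Phi_z=J+\mathcal E_2=1+O(\kappa+\e^a)$. So $z\mapsto\Phi(t,x,z)$ is invertible, and its range contains $[-d+1,d-1]$. Let $\bU^{\rm app}(t,x,y)$ be $(H,u,v)$ expressed in the variable $y$. Then
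\[
\|\bU^{\rm app}\|_{W^{1,\infty}}\le C\e^{-1},\qquad\|\bU^{\rm app}\|_{W^{3,\infty}}\le\e^{-C}.
\]
By the formulas following \eqref{N} and by \eqref{div}, $\bU^{\rm app}$ solves \eqref{sym} up to an error bounded by $\e^{-C}h$. Its characteristic speeds are less than $c_*-1$.

Let $\bU$ denote the sheet in the variables $(H,u,v)$. For $\pm z\ge\ell$ we have $V-V^\pm=O(\e^a)$ in $W^{3,\infty}$. Hence $\bU^{\rm app}-\bU$ is $O(\e^a)$ in $L^\infty$ where $|y-\psi|\ge C\e^a$, and in $W^{3,\infty}$ where $|y|\ge\frac12$.

Take a cutoff $\chi_2(y)$ equal to $1$ for $|y|\le d-2$ and to $0$ for $|y|\ge d-1$. As initial data $\bU^\e_0$ we take the mollification, at scale $h$, of
\[
\chi_2\bU^{\rm app}(0)+(1-\chi_2)\bU(0).
\]

\smallskip
\emph{The region containing the layer.} Let $K_t=\{|y|\le d-3-c_*t\}$ in the periodic case. In the case of $\R^2$, let $K_t$ be the disc of radius $d-3-c_*t$. We use the local existence, continuation and finite propagation theory for symmetric hyperbolic systems \cite[Chapter 2]{Ma}. It gives a smooth solution $\bU^\e$ in $K_t$ for small $t$. This solution can be continued, and stays smooth, as long as its $H^3(K_t)$ norm is bounded and its values stay in a compact subset of the hyperbolic region.

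Assume that $\|\bU^\e-\bU^{\rm app}\|_{W^{1,\infty}(K_t)}\le\e$ on some interval $[0,t_1]\subset[0,T]$. On this interval the lateral boundary of $K_t$ is space-like, and the first derivatives of $\bU^\e$ are bounded by $C/\e$. The energy estimates for the difference in $L^2$, and for the solution in $H^3$, give
\[
\|\bU^\e-\bU^{\rm app}\|_{L^2(K_t)}\le e^{C/\e}h,\qquad\|\bU^\e\|_{H^3(K_t)}\le e^{C/\e}.
\]
By the inequality $\|f\|_{W^{1,\infty}}\le C\|f\|_{L^2}^{1/3}\|f\|_{H^3}^{2/3}$, which holds uniformly on the sets $K_t$,
\[
\|\bU^\e-\bU^{\rm app}\|_{W^{1,\infty}(K_t)}\le e^{C/\e}e^{-\frac13\e^{-3/2}}\le\e/2
\]
for small $\e$. By continuity, $\bU^\e$ exists in $K_t$ up to $t=T$ and satisfies this bound. In the case of $\R^2$, the sets $K_t$ contain the disc of radius $R$, and the construction is finished.

\smallskip
\emph{The far field in the periodic case.} On $\{\pm y\ge\frac34\}$ we have $\|\bU_0^\e-\bU(0)\|_{H^3}\le C\e^a$. So the data there are within $C(\kappa+\e^a)$ of the constant state $(0,\pm1,0)$ in $H^3$. Cut off this perturbation in $\frac34\le\pm y\le1$. The small data theory gives a smooth solution on $[0,T]$, uniformly bounded in $W^{1,\infty}$. In the region $\{\pm y\ge1+c_*t\}$, the $H^2$ energy estimate shows that it differs from $\bU$ by $O(\e^a)$ in $H^2$, hence in $L^\infty$. Since $d-4>2c_*T$, these two regions overlap $K_t$ for all $t\le T$. The solutions agree on the overlaps by local uniqueness. Together they form a smooth solution on $[0,T]\times\T_L\times\R$.

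\smallskip
Properties (1) and (2) follow from the preceding bounds. For (3), set $\psi_0^\e(x)=\Phi(0,x,0)$. Since $J^c=1$ at $t=0$, \eqref{final} gives
\[
\Phi(0,x,z)-\psi^\e_0(x)=z\big(1+O(\e^a)\big).
\]
As $YU_s'(Y)$ is bounded, $U_\e(z)=U_s\big((y-\psi^\e_0)/\e\big)+O(\e^a)$. Now (3) follows from \eqref{final}, \eqref{comp1} and the initial data chosen for \eqref{layer}. \qed

\medskip
\underline{\it Proof of Theorem \ref{thm2}.}
We use a translation, an isometry, a Galilean transformation and a change of units. After these, the given point is the origin, the front is a graph with $\psi=\psi_t=\psi_x=0$ there, and the two states at the origin are $(1,\pm1,0)$. The hypothesis then means that $m>1$.

The dilated functions
\[
(\rho,\bu)\big(r(t-\tfrac12),rx,ry\big),\qquad r^{-1}\psi\big(r(t-\tfrac12),rx\big)
\]
again form a vortex sheet. As $r\to0$, it converges to the planar sheet in every piecewise $C^j$ norm on bounded sets. The proof of Theorem \ref{thm1} for $\R^2$, with $T=R=1$, uses only the smallness of the $C^{n-2}$ norm on a fixed bounded set. It therefore applies for one sufficiently small $r$. Undoing the dilation gives the result. \qed

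\end{document}
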